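\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\dn}{\partial_\nu}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{\textbf{On global exact controllability of waves in a cavity\\ by moving walls}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
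\maketitle

\begin{abstract}
We consider the Dirichlet wave equation in a smooth bounded domain of dimension at least two. The only control is the motion of the boundary, which must be slower than the waves. We show that any nonzero smooth state can be steered exactly to any other, with the domain returning to its initial position. The motion can be taken arbitrarily small, or else of any prescribed duration larger than twice the circumradius. This threshold is optimal for centrally symmetric domains. Finitely many waves can be controlled simultaneously and approximately from an arbitrarily small piece of the wall, subject only to linear independence and conservation of the symplectic form.
\end{abstract}

\section{Introduction}

A moving mirror exchanges energy with the waves that it reflects. This mechanism underlies parametric amplification in cavities and the dynamical Casimir effect~\cite{Moore}, and it has been proposed as a way of performing operations on the modes of a field~\cite{Bruschi}. It leads to a basic question of control theory: which states can be obtained from a given wave by moving the wall of the cavity that contains it?

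When the control is a source term or a boundary value, the controllability of the wave equation is well understood~\cite{Lions,BLR,LLTT}, and results are also available in domains with a prescribed motion~\cite{BardosChen}. Much less is known when the control multiplies the state. For control potentials, exact controllability in the energy space fails~\cite{BMS}. One has local exact controllability in more regular spaces in dimension one~\cite{Beauchard}, and global approximate controllability on tori~\cite{BPP}. Control by the wall is more singular. After the domain is fixed by a change of variables, the control appears nonlinearly in the principal part of the equation, and differentiating the solution with respect to it loses a derivative.

Wall motions that decrease the energy of a wave were studied by Zol\'esio and Truchi~\cite{ZT}, and Gugat~\cite{Gugat} determined the optimal ones for a string. The work closest to ours is that of Touboul~\cite{Touboul}. He studied by linearization a local problem, in which the target is the restriction of the solution to an interior subdomain and is close to the uncontrolled one. For the Schr\"odinger equation, global approximate controllability by moving walls is known on an interval~\cite{BLP} and in higher dimension~\cite{DJT}. Those proofs use the conservation of the $L^2$ norm, whereas a wall can change the energy of a wave. To our knowledge, global controllability of the wave equation by the motion of the boundary was open, even in the approximate sense.

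Here we prove global \emph{exact} controllability between nonzero smooth states, in every smooth bounded connected domain of dimension $d\geq2$, cf.\ Theorem~\ref{thm:exact}. No geometric or spectral assumption is made on the domain. The control time can be chosen independently of the states, and we find its optimal threshold for centrally symmetric domains. We also determine the strong closure of the set of propagators, cf.\ Theorem~\ref{thm:sim}. The corresponding statements are false for $d=1$.

The approximate part of the proof adapts known techniques. Resonances are removed by analytic perturbation and Baire's theorem, as in~\cite{PS} and~\cite{BLP}, using the codimension-two property of eigenvalue crossings~\cite{Teytel}. Pairs of modes are then excited at resonance, as is customary for cavities~\cite{Bruschi} and for bilinear quantum systems~\cite{Chambrion}. The exact part avoids the loss of derivatives altogether: we solve a \emph{linear} boundary control problem and take a nodal surface of its solution as the wall. This requires a reference wave whose normal derivative is nonzero at some reflection or gliding point of every ray, and we show that such waves exist.

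Section~\ref{sec:main} describes the control system and states the theorems. Section~\ref{sec:est} contains the well-posedness result and the estimates that we need. The theorems are proven in Section~\ref{sec:proof}, and Section~\ref{sec:concl} lists the questions that remain.

\section{Preliminaries and main results}\label{sec:main}

A \emph{cavity} is a bounded connected open set $\Omega\subset\R^d$, $d\geq2$, whose closure is a $\mathrm C^\infty$ manifold with boundary $\partial\Omega$. Its outer unit normal is $\nu$, and $R(\Omega)$ is the radius of the smallest closed ball containing it. We write $\Box=\partial_t^2-\Delta$. Solutions are real-valued.

\subsection{Dynamics of waves in a moving cavity}

The energy space is $\HH^0=H^1_0(\Omega)\times L^2(\Omega)$, with $\|(u,p)\|_0^2=\int_\Omega|\nabla u|^2+p^2$ and scalar product $\langle\cdot,\cdot\rangle$. The operator $A(u,p)=(p,\Delta u)$ is skew-adjoint and invertible on it. For $k\in\mathbb N$ let $\HH^k=\HH^k(\Omega)$ be the domain of $A^k$, with the norm $\|z\|_k=\|A^kz\|_0$, which is equivalent to that of $H^{k+1}\times H^k$. The \emph{smooth states} form the Fr\'echet space
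\[
\HH^\infty=\bigcap_k\HH^k=\bigl\{(u,p)\in \mathrm C^\infty(\Ob)^2\ \big|\ \Delta^ju=\Delta^jp=0\text{ on }\partial\Omega\text{ for all }j\geq0\bigr\}.
\]
We denote by $u_z(t)$ the first component of $\e^{tA}z$. The symplectic form and the time reversal are
\[
\sigma\bigl((u,p),(u',p')\bigr)=\int_\Omega up'-pu',\qquad J(u,p)=(u,-p).
\]
Notice that $\sigma(Az,z')=\langle z,z'\rangle$.

Let $\varphi_j$ be an orthonormal basis of Dirichlet eigenfunctions, $-\Delta\varphi_j=\omega_j^2\varphi_j$ with $0<\omega_1\leq\omega_2\leq\cdots$, and set $f_j=\dn\varphi_j$. The normal derivative of an eigenfunction cannot vanish on a nonempty open subset of $\partial\Omega$, because its extension by zero across that subset would be analytic. Let $E_N$ be the span of $(\varphi_j,0)$ and $(0,\varphi_j)$, $j\leq N$, and let $P_N$ be the orthogonal projection onto it. We identify $z\in E_N$ with $c\in\mathbb C^N$ through
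\begin{equation}\label{eq:modes}
u_z(t)=\sum_{j\leq N}(2\omega_j)^{-1/2}\bigl(c_j\e^{\ii\omega_jt}+\bar c_j\e^{-\ii\omega_jt}\bigr)\varphi_j .
\end{equation}
Then $\sigma(z,z')=2\operatorname{Im}\sum_j c_j\bar c_j'$.

\begin{definition}
A \emph{motion} of $\Omega$ of duration $T$ is a smooth map $\Phi:[0,T]\times\Ob\to\R^d$ such that every $\Phi_t$ is an embedding, $\Phi_0=\id$, $|\partial_t\Phi|<1$, and $\partial_t\Phi=0$ for $t$ near $0$ and $T$. The motion is
\begin{itemize}
\item \emph{cyclic} if $\Phi_T=\id$;
\item \emph{$(m,\eta)$-small} if $\|\Phi-\id\|_{\mathrm C^m([0,T]\times\Ob)}<\eta$;
\item \emph{supported in} an open set $O\subset\R^d$ if all the $\Phi_t$ equal the identity outside a fixed compact subset of $O$.
\end{itemize}
\end{definition}

Motions can be concatenated, and the \emph{reverse} of $\Phi$ is the motion $\Phi_{T-t}\circ\Phi_T^{-1}$ of $\Phi_T(\Omega)$. With $\Omega_t=\Phi_t(\Omega)$, the control system is
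\begin{equation}\label{eq:wave}
\Box u=0\ \text{ in }\Omega_t,\qquad u=0\ \text{ on }\partial\Omega_t,\qquad (u,\partial_tu)(0)=z .
\end{equation}
The following standard facts are justified in Section~\ref{sec:est}.

\begin{proposition}\label{prop:wp}
For $z\in\HH^\infty(\Omega)$, problem~\eqref{eq:wave} has a unique smooth solution. The propagator $U_\Phi z=(u,\partial_tu)(T)$ extends to an isomorphism $\HH^k(\Omega)\to\HH^k(\Omega_T)$ for every $k$, and it preserves $\sigma$. The reverse motion has propagator $JU_\Phi^{-1}J$. Every point of $\supp U_\Phi z$ lies within distance $T$ of $\supp z$.
\end{proposition}

\subsection{Controllability of waves in a moving cavity}

By Proposition~\ref{prop:wp}, a nonzero smooth state can only be steered to nonzero smooth states. Our main result says that all of them are reached.

\begin{theorem}\label{thm:exact}
Let $\Omega$ be a cavity.
\begin{itemize}
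\item[(i)] For all $z,z'\in\HH^\infty\setminus\{0\}$, $m\geq1$ and $\eta>0$, there is a cyclic $(m,\eta)$-small motion $\Phi$ with $U_\Phi z=z'$.
\item[(ii)] For all $z,z'\in\HH^\infty\setminus\{0\}$ and $T>2R(\Omega)$, there is a cyclic motion $\Phi$ of duration $T$ with $U_\Phi z=z'$.
\item[(iii)] If $T<\diam\Omega$, there are $z,z'\in\HH^\infty\setminus\{0\}$ such that $\|U_\Phi z-z'\|_0\geq\|z'\|_0$ for every cyclic motion of duration $T$.
\end{itemize}
\end{theorem}

The second result concerns several waves, not necessarily smooth, driven by the same wall.

\begin{theorem}\label{thm:sim}
Let $\Omega$ be a cavity, $k\geq0$ and $\epsilon>0$. Let $(z_1,\dots,z_q)$ and $(z_1',\dots,z_q')$ be two linearly independent families in $\HH^k$ with $\sigma(z_i,z_j)=\sigma(z_i',z_j')$ for all $i,j$. Then there is a cyclic motion $\Phi$ with
\[
\|U_\Phi z_i-z_i'\|_k<\epsilon,\qquad i=1,\dots,q.
\]
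It can be required to satisfy either one of the following conditions:
\begin{itemize}
\item[(i)] it is $(m,\eta)$-small and supported in $O$, for any given $m\geq1$, $\eta>0$ and open set $O$ meeting $\partial\Omega$;
\item[(ii)] it has any given duration $T>2R(\Omega)$.
\end{itemize}
\end{theorem}

Two consequences are immediate.
\begin{itemize}
\item The infimum of the times of global controllability, exact or approximate, lies between $\diam\Omega$ and $2R(\Omega)$. It equals $\diam\Omega$ if $\Omega$ is centrally symmetric. In general $2R(\Omega)<\sqrt2\diam\Omega$, by Jung's theorem.
\item The strong closure of the set of propagators of cyclic motions consists of all bounded operators on $\HH^0$ that preserve $\sigma$.
\end{itemize}

\begin{remark}
The assumption $d\geq2$ is necessary. On a moving interval one has $u=F(t+x)-G(t-x)$, and reflection at an endpoint carries a value of $F$ to the same value of $G$. The set of values of $F(t+\cdot)$ and $G(t-\cdot)$ on $\Ob_t$ is therefore an interval independent of $t$. Its length is a continuous norm on the energy space. Hence $z\neq0$ cannot be steered arbitrarily close to $2z$.
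\end{remark}

The proofs are divided into four steps.
\begin{itemize}
\item[(a)] A small localized deformation makes the frequencies $\omega_j$ rationally independent.
\item[(b)] In such a cavity, resonant vibrations of the wall approximate all symplectic maps of finitely many modes. This gives Theorem~\ref{thm:sim}(i).
\item[(c)] Nodal surfaces give exact controllability between two open sets of smooth states. Together with (b), this gives Theorem~\ref{thm:exact}(i).
\item[(d)] Performing the control in a contracted copy of the cavity gives the bound on the time.
\end{itemize}

\section{Existence of solutions and uniform estimates}\label{sec:est}

Set $v(t,y)=u(t,\Phi_t(y))$. By the chain rule, $(\Box u)(t,\Phi_t(y))=Lv(t,y)$, where
\begin{equation}\label{eq:L}
Lv=\partial_t^2v-2b\cdot\nabla\partial_tv-\dv(G\nabla v)+Qv,
\end{equation}
\[
b=(D\Phi_t)^{-1}\partial_t\Phi,\qquad G=(D\Phi_t)^{-1}(\mathbb I-\partial_t\Phi\otimes\partial_t\Phi)(D\Phi_t)^{-\top}.
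\]
Here $Q$ is a first order operator in $(t,y)$, whose coefficients are smooth functions of the first two derivatives of $\Phi$ and vanish for $\Phi=\id$. The matrix $G$ is positive definite because $|\partial_t\Phi|<1$. We use the notation
\[
|v(t)|_k=\sum_{|\alpha|\leq k}\|\partial_{t,y}^\alpha v(t)\|_{L^2(\Omega)},\qquad |v(t)|_{-1}=0 .
\]

\begin{lemma}\label{lem:energy}
Let $L$ be any operator of the form~\eqref{eq:L} with smooth coefficients on $I\times\Ob$, where $I$ is a compact interval and $G$ is symmetric. Suppose that $G\geq M^{-1}$ and that the coefficients are bounded by $M$ in $\mathrm C^{k+2}$. Let $\varepsilon\leq M$ bound the $\mathrm C^{k+1}$ norms of $b$, of $\partial_tG$ and of the coefficients of $Q$. There is $C=C(\Omega,k,M)$ such that, for every smooth $v$ vanishing on $I\times\partial\Omega$ and all $s,t\in I$,
\begin{align}
|v(t)|_{k+1}&\leq C\Bigl(\sum_{i\leq k}|\partial_t^iv(t)|_1+|Lv(t)|_{k-1}\Bigr),\label{eq:ell}\\
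|v(t)|_{k+1}&\leq C\e^{C\varepsilon|t-s|}\Bigl(|v(s)|_{k+1}+(1+|t-s|)\sup_I|Lv|_k\Bigr).\label{eq:gron}
\end{align}
\end{lemma}

\begin{proof}
For $i\leq k-1$, apply $\partial_t^i$ to~\eqref{eq:L} and use elliptic regularity for $\dv(G\nabla\,\cdot)$ with Dirichlet conditions:
\[
\|\partial_t^iv\|_{H^{k+1-i}}\leq C\bigl(\|\partial_t^{i+2}v\|_{H^{k-1-i}}+\|\partial_t^{i+1}v\|_{H^{k-i}}+|Lv|_{k-1}+|v|_k\bigr).
\]
Descending induction on $i$ and induction on $k$ give~\eqref{eq:ell}.

For $w$ vanishing on the boundary let $\mathcal E(w)=\int_\Omega(\partial_tw)^2+G\nabla w\cdot\nabla w$. Since $2\int(b\cdot\nabla\partial_tw)\partial_tw=-\int(\dv b)(\partial_tw)^2$, we have
\[
\bigl|\tfrac{\mathrm d}{\mathrm dt}\mathcal E(w)\bigr|\leq C\varepsilon\,\mathcal E(w)+2\|Lw\|_{L^2}\,\mathcal E(w)^{1/2}.
\]
For $i\leq k$ the commutator $[\partial_t^i,L]$ has order at most $k+1$ and coefficients bounded by $C\varepsilon$. By~\eqref{eq:ell}, the sum $\mathcal E_k=\sum_{i\leq k}\mathcal E(\partial_t^iv)$ therefore satisfies $|\mathcal E_k'|\leq C\varepsilon\mathcal E_k+C|Lv|_k\mathcal E_k^{1/2}$. Gronwall's inequality and~\eqref{eq:ell} give~\eqref{eq:gron}.
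\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
Near $t=0$ the solution is $u_z$. It continues to a smooth solution by the theory of the mixed Dirichlet problem for~\eqref{eq:L}, see~\cite{Ikawa} or~\cite[Section~24.1]{Hormander}. While the wall is at rest, $|v(t)|_{k+1}$ is equivalent to the $\HH^k$ norm of the state. Thus~\eqref{eq:gron} gives uniqueness and boundedness. Replacing $t$ by $T-t$ gives the inverse and the formula for the reverse motion. Green's formula shows that $\sigma$ is conserved, since both solutions vanish on the wall.

For the last assertion, use the energy identity for the timelike field $X=\partial_t+(\partial_t\Phi\circ\Phi_t^{-1})\cdot\nabla$ in a backward light cone. The flux through the wall vanishes, because $X$ is tangent to it and $Xu=0$ there. The flux through the cone has the usual sign, and Gronwall's inequality applies.
\end{proof}

We also need estimates that remain uniform as the cavity shrinks to a point. For $\ell>0$ define $W_\ell:\HH^k(\ell\Omega)\to\HH^k(\Omega)$ by
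\[
W_\ell(u,p)=\bigl(\ell^{(d-1)/2}u(\ell\,\cdot),\ \ell^{(d+1)/2}p(\ell\,\cdot)\bigr).
\]
This map preserves $\sigma$ and commutes with $J$.

\begin{lemma}\label{lem:shrink}
Suppose that $|y|\leq R$ on $\Omega$, and let $T>2R$. There are motions $\Phi^n$, of durations $t_n\to t_\infty<T/2$, with $\Phi^n_{t_n}=\ell_n\id$ and $\ell_n\to0$, such that $C_n=W_{\ell_n}U_{\Phi^n}$ and $C_n^{-1}$ are bounded on each $\HH^k(\Omega)$ uniformly in $n$.
\end{lemma}

\begin{proof}
Choose $0<\kappa<1/R$ and $\delta>0$ with $\delta+1/\kappa<T/2$. Let $\beta:[0,\infty)\to[0,1]$ be smooth, zero near $0$ and equal to $1$ on $[\delta,\infty)$. For $n>2\delta$ and $s\in[0,n]$ set
\[
\kappa_n(s)=\kappa\beta(s)\beta(n-s),\qquad \ell(s)=\exp\Bigl(-\int_0^s\kappa_n\Bigr),\qquad t(s)=\int_0^s\ell .
\]
Since $\mathrm d\ell/\mathrm dt=-\kappa_n$, the formula $\Phi^n_{t(s)}(y)=\ell(s)y$ defines a motion. Its final scale $\ell_n=\ell(n)$ tends to zero, and $t_n=t(n)$ converges to a limit $t_\infty\leq\delta+1/\kappa$.

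Let $\mathcal D=y\cdot\nabla+(d-1)/2$, whose formal adjoint is $\mathcal D^*=-\mathcal D-1$. If $u$ solves~\eqref{eq:wave}, then $(v,p)=W_{\ell(s)}(u,\partial_tu)(t(s))$ satisfies $\partial_sv=p-\kappa_n\mathcal Dv$ and $\partial_sp=\Delta v+\kappa_n\mathcal D^*p$. Hence
\begin{equation}\label{eq:selfsim}
(\partial_s-\kappa_n\mathcal D^*)(\partial_s+\kappa_n\mathcal D)v-\Delta v=0,\qquad v|_{\partial\Omega}=0 .
\end{equation}
This has the form~\eqref{eq:L} with $G=\mathbb I-\kappa_n^2\,y\otimes y$. On $[0,\delta]$ and on $[n-\delta,n]$, estimate~\eqref{eq:gron} applies in both directions with constants independent of $n$.

On $[\delta,n-\delta]$ the equation is autonomous. Multiplying it by $\partial_sv$ shows that
\[
\mathcal M(v)=\|\partial_sv\|_{L^2}^2+\|\nabla v\|_{L^2}^2-\kappa^2\|\mathcal Dv\|_{L^2}^2
\]
is conserved; this is the dilation identity of Morawetz~\cite{Morawetz}. An integration by parts gives
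\[
\|\mathcal Dv\|_{L^2}^2=\|y\cdot\nabla v\|_{L^2}^2-\tfrac{d^2-1}{4}\|v\|_{L^2}^2\leq R^2\|\nabla v\|_{L^2}^2,
\]
so $\mathcal M(v)$ is equivalent to $|v|_1^2$. Each $\partial_s^iv$ also solves~\eqref{eq:selfsim} on this interval. Therefore $\sum_{i\leq k}\mathcal M(\partial_s^iv)$ is conserved, and by~\eqref{eq:ell} it is equivalent to $|v|_{k+1}^2$.
\end{proof}

\section{Proving controllability by the motion of the wall}\label{sec:proof}

\begin{definition}
A cavity is \emph{non-resonant} if its frequencies $\omega_1,\omega_2,\dots$, listed with multiplicity, are linearly independent over $\mathbb Q$. It has \emph{finite contact} if no straight line is tangent to its boundary to infinite order.
\end{definition}

\subsection{Step one: a non-resonant cavity}

\begin{proposition}\label{prop:nonres}
Let $O$ be an open set meeting $\partial\Omega$, and let $m\geq1$. There are $\theta\in\mathrm C_c^\infty(O;\R^d)$, arbitrarily small in $\mathrm C^m$, such that $\Omega^\theta=(\id+\theta)(\Omega)$ is non-resonant. If $O=\R^d$, then $\Omega^\theta$ can also be required to have finite contact.
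\end{proposition}

\begin{proof}
Take an open ball $B$ centered on $\partial\Omega$ with $\overline B\subset O$. Let $\mathcal X$ be the Fr\'echet space of smooth vector fields on $\R^d$ that vanish outside $\Omega\cup B$. Let $\mathcal U$ be the connected component of $0$ in the open set of $\theta\in\mathcal X$ for which $\id+\theta$ is a diffeomorphism. Fix $\gamma\in\mathbb Z^N\setminus\{0\}$ and consider the continuous function
\[
F(\theta)=\sum_{j\leq N}\gamma_j\,\omega_j(\Omega^\theta),\qquad\theta\in\mathcal U .
\]

\emph{(a) $F$ is not identically zero.} Let $S$ be a union of $N$ open balls with disjoint closures contained in $\Omega$. Choose radii with rationally independent inverses, and so close to each other that the first $N$ frequencies of $S$ are the lowest frequencies of the $N$ balls. Then $\sum\gamma_j\omega_j(S)\neq0$.

Since $d\geq2$, the open set $D=(\Omega\cup B)\setminus\overline S$ is connected. Given $\delta>0$, choose finitely many disjoint closed balls $K_i\subset D$ that cover $D$ up to measure $\delta$. There is an isotopy, compactly supported in $D$, from the identity to a diffeomorphism $\Psi$ that maps all the $K_i$ into $B\setminus\Ob$. Indeed, one can first contract each ball towards its center, and such isotopies act transitively on tuples of distinct points of $D$. For $\theta=\Psi^{-1}-\id\in\mathcal U$ we get $S\subset\Omega^\theta\subset\Omega\cup B$ and $|\Omega^\theta\setminus S|\leq\delta$.

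By monotonicity, $\omega_j(\Omega^\theta)\leq\omega_j(S)$. Thus the first $N$ eigenfunctions, extended by zero, are bounded in $H^1$. As $\delta\to0$, a subsequence converges weakly in $H^1$ and strongly in $L^2$. The limits are orthonormal and vanish almost everywhere outside $S$, so they belong to $H^1_0(S)$. The min-max principle gives $\omega_j(\Omega^\theta)\to\omega_j(S)$ for $j\leq N$. Hence $F(\theta)\neq0$ for small $\delta$.

\emph{(b) If $F$ vanishes near some $\theta'\in\mathcal U$, it vanishes at every $\theta''\in\mathcal U$.} We recall Hadamard's formula for multiple eigenvalues~\cite{Henry,Kato}. Let $\psi_1,\dots,\psi_r$ be an orthonormal basis of the eigenspace of an eigenvalue $\lambda$ of $\Omega^\theta$. For small $\xi$ in a finite-dimensional subspace of $\mathcal X$, the eigenvalues of $\Omega^{\theta+\xi}$ near $\lambda$ are those of a symmetric matrix $M(\xi)$, analytic in $\xi$, with
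\[
M_{ab}(\xi)=\lambda\delta_{ab}-\int_{\partial\Omega^\theta}(\tilde\xi\cdot\nu)\,\dn\psi_a\,\dn\psi_b+\mathcal O(|\xi|^2),\qquad\tilde\xi=\xi\circ(\id+\theta)^{-1}.
\]
For an orthonormal pair $\psi_1,\psi_2$ in one eigenspace, the linear map
\begin{equation}\label{eq:rank}
\mathcal X\ni\xi\longmapsto\int_{\partial\Omega^\theta}(\tilde\xi\cdot\nu)\bigl((\dn\psi_1)^2-(\dn\psi_2)^2,\ \dn\psi_1\,\dn\psi_2\bigr)\in\R^2
\end{equation}
is onto. Otherwise a nonzero traceless quadratic form in $(\dn\psi_1,\dn\psi_2)$ would vanish on $(\id+\theta)(B\cap\partial\Omega)$. Such a form is a product of two real linear forms. The normal derivative of some eigenfunction would then vanish on an open subset of the boundary, which is impossible.

Join $\theta'$ to $\theta''$ by a polygonal path in $\mathcal U$. Consider the triples $(\theta,\psi_1,\psi_2)$ as above for which the eigenvalue is one of the first $N$. By elliptic estimates, those lying over a compact set of $\theta$ form a compact set, the eigenfunctions being pulled back to $\mathrm C^1(\Ob)$. Surjectivity is an open condition. Hence there are a finite-dimensional subspace $Y\subset\mathcal X$ containing the path, and a connected open neighborhood $V$ of the path in $Y\cap\mathcal U$, such that~\eqref{eq:rank} restricted to $Y$ is onto for all triples with $\theta\in V$.

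Let $\Sigma$ be the closed subset of $V$ where one of the first $N$ eigenvalues is multiple. It is the countable union of the sets
\[
\{\omega_{j-1}<\omega_j=\dots=\omega_{j+r-1}<\omega_{j+r}\},\qquad j\leq N,\quad r\geq2,\quad\omega_0=0 .
\]
Near each of its points, such a set is contained in $\{M_{11}-M_{22}=M_{12}=0\}$, which is a submanifold of codimension two. Thus $\Sigma$ has Hausdorff codimension at least two, and $V\setminus\Sigma$ is connected and dense. On it $F$ is analytic and vanishes on a nonempty open subset. It follows that $F=0$ on $V$.

\emph{(c) Conclusion.} By (a) and (b), each of the countably many functions $F$ has a nowhere dense zero set. Baire's theorem gives arbitrarily small $\theta\in\mathcal X$ for which $\Omega^\theta$ is non-resonant. Multiplying a small $\theta$ by a fixed function in $\mathrm C_c^\infty(O)$ equal to $1$ on $B$ changes neither $\theta|_{\partial\Omega}$ nor $\Omega^\theta$.

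If $O=\R^d$, first approximate a defining function of $\Omega$ in $\mathrm C^{m+1}$ by a polynomial $P$. Near $\partial\Omega$, the zero set of $P$ is the boundary of a $\mathrm C^m$-small deformation of $\Omega$. The restriction of $P$ to a line cannot vanish to order greater than $\deg P$ at a point of this boundary, since the whole line would then lie in the boundary. By compactness, this bound on the order of contact persists under perturbations that are small in $\mathrm C^{\deg P+1}$. It suffices to apply the first part to the deformed cavity.
\end{proof}

\begin{remark}\label{rem:transfer}
Let $\Theta_t=\id+\beta(t)\theta$, where $\beta$ is a smooth step from $0$ to $1$. Given a cyclic motion $\Phi$ of $\Omega^\theta$, the concatenation of $\Theta$, $\Phi$ and the reverse of $\Theta$ is a cyclic motion of $\Omega$, with propagator $(JU_\Theta^{-1}J)\,U_\Phi\,U_\Theta$. It is $(m,\eta)$-small if $\theta$ and $\Phi$ are small enough, and it is supported in $O$ if $\Phi$ is. The outer factors are $\sigma$-preserving isomorphisms for every $k$, and $O$ meets $\partial\Omega^\theta$. Statements about small motions can therefore be proven in $\Omega^\theta$.
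\end{remark}

\subsection{Step two: approximate controllability by resonant vibrations}

For $S$ in the symplectic group $\mathrm{Sp}(E_N)$, write $\hat S=SP_N+(\mathbb I-P_N)$.

\begin{proposition}\label{prop:res}
Let $\Omega$ be non-resonant, let $O$ be an open set meeting $\partial\Omega$, and fix $k,m,\eta$. For every $S\in\mathrm{Sp}(E_N)$, the operator $\hat S$ is the strong limit on $\HH^k$ of a sequence of propagators of cyclic $(m,\eta)$-small motions supported in $O$.
\end{proposition}

\begin{proof}
The set of $S$ with this property is closed under products, because strongly convergent sequences are bounded. For $j\leq l\leq N$ and $\zeta\in\mathbb C$, define $Z$ on $E_N\simeq\mathbb C^N$ by
\[
(Zc)_j=\zeta\bar c_l,\qquad (Zc)_l=\zeta\bar c_j,\qquad (Zc)_i=0\quad\text{for }i\neq j,l .
\]
These maps span the space $\mathfrak p$ of symmetric elements of $\mathfrak{sp}(2N,\R)$, and $\mathfrak p+[\mathfrak p,\mathfrak p]=\mathfrak{sp}(2N,\R)$. Every $S$ is therefore a finite product of maps $\e^Z$, and it suffices to treat $S=\e^Z$.

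Let $\xi\in\mathrm C_c^\infty(O;\R^d)$, $\alpha\in\R$, $\mu=\omega_j+\omega_l$, and $a\in\mathrm C_c^\infty((0,1))$ with $\int a=1$. For small $\varepsilon$, the formulas
\[
\Phi_t=\id+\varepsilon X,\qquad X(t,y)=a(\varepsilon t)\cos(\mu t+\alpha)\,\xi(y),\qquad 0\leq t\leq1/\varepsilon,
\]
define a cyclic $(m,\eta)$-small motion supported in $O$. By~\eqref{eq:gron}, its propagator $U_\varepsilon$ is bounded on $\HH^k$ uniformly in $\varepsilon$. Expanding the chain rule to first order gives
\begin{equation}\label{eq:expand}
Lv=\Box v+\varepsilon\bigl(X\cdot\nabla\Box v-\Box(X\cdot\nabla v)\bigr)+\varepsilon^2L_\varepsilon'v .
\end{equation}
Here $L_\varepsilon'$ has order two, and all derivatives of its coefficients are bounded uniformly in $\varepsilon$.

Let $z\in E_{N'}$ with $N'\geq N$. We construct an approximate solution depending on $t$ and on the slow time $s=\varepsilon t$:
\[
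v_{\rm app}=v_0+\varepsilon(X\cdot\nabla v_0+w).
\]
The function $v_0(s,t,y)$ is given by~\eqref{eq:modes} with $N'$ coefficients $c_i(s)$, and $c(0)$ represents $z$. The corrector $w(s,t,y)$ is required to solve, with $s$ as a parameter,
\begin{equation}\label{eq:corr}
\Box w=-2\partial_s\partial_tv_0\ \text{ in }\Omega,\qquad w=-a(s)\cos(\mu t+\alpha)(\xi\cdot\nu)\,\dn v_0\ \text{ on }\partial\Omega .
\end{equation}
The data are trigonometric polynomials in $t$, with frequencies $\pm\omega_i$ and $\pm\omega_i\pm\mu$, $i\leq N'$. For each such frequency $\tau$ we have to solve a problem $(-\Delta-\tau^2)w_\tau=F_\tau$, $w_\tau|_{\partial\Omega}=g_\tau$. It is solvable if $\tau^2$ is not an eigenvalue. If $\tau=\pm\omega_n$, it is solvable exactly when
\begin{equation}\label{eq:fred}
\int_\Omega F_\tau\varphi_n=\int_{\partial\Omega}g_\tau f_n .
\end{equation}
By non-resonance, the only identities $\pm\omega_i\pm\mu=\omega_n$, with $n\geq1$ arbitrary, are $\mu-\omega_l=\omega_j$ and $\mu-\omega_j=\omega_l$. Moreover,
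\[
F_{\omega_n}=-\ii(2\omega_n)^{1/2}c_n'\varphi_n,\qquad g_{\omega_j}=-\tfrac12a\,\e^{\ii\alpha}(2\omega_l)^{-1/2}\bar c_l\,(\xi\cdot\nu)f_l,
\]
and likewise with $j$ and $l$ exchanged. The conditions~\eqref{eq:fred} thus amount to $c'=a(s)Zc$, with $Z$ extended by zero and
\[
\zeta=\frac{-\ii\,\e^{\ii\alpha}}{4\sqrt{\omega_j\omega_l}}\int_{\partial\Omega}(\xi\cdot\nu)f_jf_l .
\]
Since $f_jf_l$ does not vanish identically on $O\cap\partial\Omega$, every $\zeta\in\mathbb C$ is obtained for suitable $\xi$ and $\alpha$.

Let $c$ solve this equation. Choose $w_{\pm\omega_n}$ orthogonal to $\varphi_n$, and set $w=\sum_\tau w_\tau\e^{\ii\tau t}$. Then $w$ is real, all its derivatives are bounded, and it vanishes for $s$ near $0$ and $1$. By~\eqref{eq:expand} and~\eqref{eq:corr}, $v_{\rm app}$ vanishes on $\partial\Omega$ and $|Lv_{\rm app}|_k=\mathcal O(\varepsilon^2)$ uniformly in $t$. It also agrees with the true solution near $t=0$. Applying~\eqref{eq:gron} to the difference gives
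\[
\bigl\|U_\varepsilon z-\e^{A/\varepsilon}\hat Sz\bigr\|_k=\mathcal O(\varepsilon).
\]
Finally, simultaneous Diophantine approximation and a diagonal argument give $\varepsilon_n\to0$ with $\e^{\ii\omega_i/\varepsilon_n}\to1$ for every $i$. Then $U_{\varepsilon_n}\to\hat S$ on every $E_{N'}$, and on all of $\HH^k$ by the uniform bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}(i)]
By Proposition~\ref{prop:nonres} and Remark~\ref{rem:transfer}, we may assume that $\Omega$ is non-resonant. The functionals $\sigma(z_i',\cdot)$ are linearly independent on $\bigcup_NE_N$. Hence there are $y_1,\dots,y_q$ in some $E_{N_0}$ with $\sigma(z_i',y_j)=\delta_{ij}$. For $N\geq N_0$ and a real $q\times q$ matrix $B$, set $z_i''=P_Nz_i'+\sum_lB_{il}y_l$. With $\Gamma_{ij}=\sigma(y_i,y_j)$,
\[
\sigma(z_i'',z_j'')=\sigma(P_Nz_i',P_Nz_j')+(B^\top-B+B\Gamma B^\top)_{ij}.
\]
The map $B\mapsto B^\top-B+B\Gamma B^\top$ does not depend on $N$ and is a submersion at $0$ into the antisymmetric matrices. Also, $\sigma(P_Nz_i,P_Nz_j)-\sigma(P_Nz_i',P_Nz_j')\to0$. For large $N$ we can therefore choose $B=B_N\to0$ so that $\sigma(z_i'',z_j'')=\sigma(P_Nz_i,P_Nz_j)$.

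For large $N$, both $(P_Nz_i)$ and $(z_i'')$ are linearly independent. Witt's extension theorem gives $S\in\mathrm{Sp}(E_N)$ with $SP_Nz_i=z_i''$. Then $\hat Sz_i=z_i''+(\mathbb I-P_N)z_i$ tends to $z_i'$ in $\HH^k$ as $N\to\infty$. Fix a large $N$ and apply Proposition~\ref{prop:res}.
\end{proof}

\subsection{Step three: from approximate to exact controllability}

Up to and including Proposition~\ref{prop:local}, $\Omega$ is non-resonant and has finite contact. A \emph{ray} is the projection $t\mapsto x(t)\in\Ob$ of a generalized bicharacteristic of $\Box$ in $\R\times\Ob$. We call $(t,x(t))$ a \emph{turning point} if the ray is reflected transversally there, or passes through a strictly gliding point (a gliding point with contact of order exactly two). We use three known facts. For the first two see~\cite{MS} and~\cite[Section~24.3]{Hormander}.
\begin{itemize}
\item[(R1)] Every sequence of rays has a subsequence that converges locally uniformly to a ray.
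\item[(R2)] Transversal reflections are specular and locally finite in time. Near a strictly gliding point, a ray is a unit speed geodesic of $\partial\Omega$ made of strictly gliding points. On an open interval without turning points, a ray is a straight segment traveled at unit speed.
\item[(R3)] Let $\mathcal R\subset(0,\infty)\times\partial\Omega$ be open and bounded. If every ray meets $\mathcal R$ at a nondiffractive point, in particular if it has a turning point there, then $\|z\|_0^2\leq C\int_{\mathcal R}|\dn u_z|^2$ for all $z\in\HH^0$.
\end{itemize}
Statement (R3) is the boundary observability theorem of Bardos, Lebeau and Rauch~\cite{BLR}, in the version for time-dependent regions of~\cite{LLTT}. The opposite inequality holds for every bounded $\mathcal R$, see~\cite{Lions}.

\begin{lemma}\label{lem:jets}
For every $r$ there is $N$ such that, for all $(t_0,x_0)\in\R\times\partial\Omega$, every $r$-jet at $(t_0,x_0)$ of a function on $\R\times\partial\Omega$ is the jet of $\dn u_z$ for some $z\in E_N$.
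\end{lemma}

\begin{proof}
Since $\e^{tA}E_N=E_N$, we may take $t_0=0$. Let $F\in\mathrm C^\infty(\R\times\partial\Omega)$. The boundary is non-characteristic, so the conditions $u=0$, $\dn u=F$ and $\Box u=0$ determine recursively all normal derivatives of $u$ on it. Borel's lemma gives a smooth $u$ with these Cauchy data such that $\Box u$ vanishes to infinite order on the boundary.

On the boundary, $\Delta^ju=\partial_t^{2j}u=0$, and the same holds for $\partial_tu$. Thus $z=(u,\partial_tu)(0)$ belongs to $\HH^\infty$, and $u_z$ has the same Taylor series as $u$ along $\{0\}\times\partial\Omega$. So the jet map is onto from $\HH^\infty$. By density it is onto from some $E_N$, and by compactness of $\partial\Omega$ one $N$ serves for all $x_0$.
\end{proof}

\begin{lemma}\label{lem:ref}
There are $z_*\in\HH^\infty$ and an open set $\mathcal R$ with compact closure in
\[
\mathcal G=\{(t,x)\in(0,\infty)\times\partial\Omega\mid\dn u_{z_*}(t,x)\neq0\}
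\]
such that every ray has a turning point in $\mathcal R$.
\end{lemma}

\begin{proof}
Take $N$ from Lemma~\ref{lem:jets} with $r=4d+1$. For each $x\in\partial\Omega$, the functions $t\mapsto\dn u_z(t,x)$, $z\in E_N$, form a space of dimension at least $4d+2$. Hence at least $2d+1$ of the numbers $f_1(x),\dots,f_N(x)$ are nonzero.

\emph{(a) A rank estimate.} Let $(t_i,x_i)\in\R\times\partial\Omega$ be a sequence with $t_i\to\infty$ and $0<t_{i+1}-t_i\leq\diam\Omega$. We claim that the functionals $z\mapsto\dn u_z(t_i,x_i)$ on $E_N$ span a space of dimension at least $2d$. By~\eqref{eq:modes}, this dimension is that of
\[
V=\operatorname{span}_\R\bigl\{(f_j(x_i)\e^{\ii\omega_jt_i})_{j\leq N}\ \big|\ i\geq1\bigr\}\subset\mathbb C^N .
\]
By Kronecker's theorem, every $\vartheta\in\mathbb T^N$ is the limit of $(\omega_js_n)_j$ for some $s_n\to\infty$. Write $s_n=t_{i_n}+\rho_n$ with $0\leq\rho_n\leq\diam\Omega$. Along a subsequence, $\rho_n\to\rho$ and $x_{i_n}\to x$, so that $(f_j(x)\e^{\ii(\vartheta_j-\omega_j\rho)})_j\in V$. Therefore, for some set $\mathcal J$ of $2d+1$ indices, $(\e^{2\ii\vartheta_j})_{j\in\mathcal J}$ lies in the image of the smooth map
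\[
\{v\in V\mid v_j\neq0\text{ for }j\in\mathcal J\}\times\R\ni(v,\rho)\longmapsto\bigl(\e^{2\ii\omega_j\rho}\,v_j^2/|v_j|^2\bigr)_{j\in\mathcal J}.
\]
If $\dim V\leq2d-1$, each of these images has measure zero in $\mathbb T^{2d+1}$. Then $\mathbb T^N$ would be a finite union of null sets. This proves the claim.

\emph{(b) Choice of $z_*$.} Suppose that finitely many functionals on $E_N$ depend smoothly on a point of a manifold of dimension less than $2d$, and have rank at least $2d$ everywhere. Then the union of their common kernels has measure zero. Indeed, it is covered by countably many smooth images of manifolds of dimension less than $\dim E_N$. We apply this observation to two families.

First, consider the curves $s\mapsto(t+s,\gamma(s))$, where $\gamma$ is a unit speed geodesic of $\partial\Omega$. They depend on $2d-2$ parameters. By Lemma~\ref{lem:jets}, the derivatives of orders $0,\dots,2d-1$ of $\dn u_z$ along such a curve at $s=0$ are independent functionals. Thus, for almost every $z\in E_N$, the function $\dn u_z$ does not vanish identically on any arc of any of these curves.

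Second, for $n\geq2$ consider the tuples $(t_i,x_i)_{i\leq n}$ in $\R\times\partial\Omega$ such that $t_{i+1}-t_i=|x_{i+1}-x_i|>0$, each segment $[x_i,x_{i+1}]$ is transversal to $\partial\Omega$ at both ends, and the law of reflection holds at $x_2,\dots,x_{n-1}$. We do not require the segments to stay in $\Ob$. By the implicit function theorem, these tuples form a manifold of dimension $2d-1$, with local coordinates $(t_1,x_1,x_2)$. Restrict to the open subset where the $n$ evaluation functionals have rank at least $2d$. For almost every $z\in E_N$, there is no such tuple, for any $n$, at all of whose points $\dn u_z$ vanishes.

Choose $z_*$ outside both null sets. A ray with a strictly gliding point at a positive time has a turning point in $\mathcal G$, by the first family. By (R2), any other ray is, for $t>0$, a polygonal line with infinitely many transversal reflections, separated by times at most $\diam\Omega$. By (a) and the second family, one of these reflections lies in $\mathcal G$.

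\emph{(c) Compactness.} Exhaust $\mathcal G$ by increasing relatively compact open sets $\mathcal R_n$. Suppose that for each $n$ some ray $x_n$ has no turning point in $\mathcal R_n$. By (R1) we may assume that $x_n\to x$. The ray $x$ has a turning point $(t,x(t))\in\mathcal G$. For a small open interval $I\ni t$ and large $n$, all boundary points of $x_n$ over $I$ lie in $\mathcal R_n$. By (R2), $x_n$ is affine on $I$. So is its limit $x$, which is impossible near a turning point.
\end{proof}

Set $F=\dn u_{z_*}$. Fix $\chi,\chi_1\in\mathrm C_c^\infty(\mathcal G;[0,1])$ with $\chi=1$ on $\mathcal R$ and $\chi_1=1$ on $\supp\chi$. Fix $T_*$ with $\supp\chi_1\subset(0,T_*)\times\partial\Omega$. For smooth $g$ supported in $\supp\chi_1$, let $w_g$ be the smooth solution of $\Box w=0$ in $[0,T_*]\times\Ob$ with zero initial data and boundary value $g$. Define
\[
\mathcal Kg=\e^{-T_*A}(w_g,\partial_tw_g)(T_*)\in\HH^\infty .
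\]
The map $g\mapsto w_g$ is continuous for the $\mathrm C^\infty$ topologies, as one sees by subtracting an extension of $g$ and using~\eqref{eq:gron}. The next lemma is a form of the regularity of the controls given by the Hilbert uniqueness method, cf.~\cite{DL,EZ}.

\begin{lemma}\label{lem:hum}
There is a continuous linear map $\mathcal L$ from $\HH^\infty$ to the smooth functions supported in $\supp\chi$ such that $\mathcal{KL}=\mathbb I$.
\end{lemma}

\begin{proof}
By (R3) and the opposite inequality, the formula
\[
\langle\Lambda y,z\rangle=\int_{\R\times\partial\Omega}\chi\,\dn u_y\,\dn u_z
\]
defines a bounded invertible operator $\Lambda$ on $\HH^0$. The operator $\Lambda_s=\e^{-sA}\Lambda\e^{sA}$ is given by the same formula with $\chi(t-s,x)$ in place of $\chi$. Hence $\Lambda_s$ and $\Lambda_s^{-1}$ are smooth in $s$ in operator norm. Differentiating $\e^{-sA}\Lambda^{-1}y=\Lambda_s^{-1}\e^{-sA}y$ shows that $\Lambda^{-1}$ is bounded on every $\HH^k$.

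Green's formula gives $\sigma(\mathcal Kg,z)=\int g\,\dn u_z$. For $y\in\HH^\infty$ and $g=\chi\,\dn u_y$ we obtain $\langle A^{-1}\mathcal Kg,z\rangle=\sigma(\mathcal Kg,z)=\langle\Lambda y,z\rangle$, that is, $\mathcal Kg=A\Lambda y$. It suffices to set $\mathcal L\zeta=\chi\,\dn u_y$ with $y=\Lambda^{-1}A^{-1}\zeta$.
\end{proof}

We now convert boundary values into motions of the wall.

\begin{lemma}\label{lem:nodal}
Given $m$ and $\eta$, there is $\delta_0>0$ with the following property. Let $u$ be a smooth solution of $\Box u=0$ in $[0,T_*]\times\Ob$ with $\|u-u_{z_*}\|_{\mathrm C^{m+1}}<\delta_0$. Suppose that its boundary value $g$ is supported in $\supp\chi_1$ and satisfies $gF\geq0$. Then a cyclic $(m,\eta)$-small motion of duration $T_*$ steers $(u,\partial_tu)(0)$ to $(u,\partial_tu)(T_*)$.
\end{lemma}

\begin{proof}
Write the points of a collar of $\partial\Omega$ as $x-r\nu(x)$, with $x\in\partial\Omega$ and $0\leq r\leq r_0$. Let $K$ be a compact neighborhood of $\supp\chi_1$ in $\mathcal G\cap\{t<T_*\}$. On $K\times[0,r_0]$ consider
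\[
\phi(t,x,r)=\frac{u(t,x-r\nu(x))}{F(t,x)} .
\]
For $u=u_{z_*}$ we have $\phi=0$ and $\partial_r\phi=-1$ at $r=0$. Taking first $r_0$ and then $\delta_0$ small, we obtain in general $\partial_r\phi\leq-1/2$ on $K\times[0,r_0]$, and $0\leq\phi(t,x,0)=g/F<r_0/2$.

Thus $\phi(t,x,\cdot)$ has a unique zero $h(t,x)\in[0,r_0)$. The implicit function theorem, applied to any smooth extension of $\phi$ to $r<0$, shows that $h$ is smooth in the interior of $K$. It vanishes wherever $g$ does, so it extends by zero to a function in $\mathrm C_c^\infty((0,T_*)\times\partial\Omega)$. Differentiating $\phi(t,x,h)=0$ shows that $\|h\|_{\mathrm C^m}\to0$ as $\delta_0\to0$.

Fix $\psi\in\mathrm C_c^\infty([0,r_0))$ with $\psi(0)=1$. Define
\[
\Phi_t\bigl(x-r\nu(x)\bigr)=x-\bigl(r+\psi(r)h(t,x)\bigr)\nu(x)
\]
on the collar, and $\Phi_t=\id$ elsewhere. For small $\delta_0$ this is a cyclic $(m,\eta)$-small motion. Since $h\geq0$, we have $\Omega_t\subset\Omega$, and $u=0$ on $\partial\Omega_t$ by construction. The restriction of $u$ to the moving cavity is therefore the solution of~\eqref{eq:wave}.
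\end{proof}

\begin{proposition}\label{prop:local}
Given $m$ and $\eta$, there are nonempty open sets $\mathcal V,\mathcal V'\subset\HH^\infty$ such that every $z\in\mathcal V$ can be steered exactly to every $z'\in\mathcal V'$ by a cyclic $(m,\eta)$-small motion of duration $T_*$.
\end{proposition}

\begin{proof}
Let $g_0=\delta\chi_1F$, with $\delta>0$ so small that $\|w_{g_0}\|_{\mathrm C^{m+1}}<\delta_0/2$. Set $z_*'=\e^{T_*A}(z_*+\mathcal Kg_0)$. For $z,z'\in\HH^\infty$ define
\[
\zeta=\e^{-T_*A}(z'-z_*')-(z-z_*),\qquad g=g_0+\mathcal L\zeta,\qquad u=u_z+w_g .
\]
The initial state of $u$ is $z$, and its final state is $\e^{T_*A}(z+\mathcal Kg_0+\zeta)=z'$. For $(z,z')$ in a neighborhood $\mathcal V\times\mathcal V'$ of $(z_*,z_*')$, continuity gives
\[
\|u-u_{z_*}\|_{\mathrm C^{m+1}}<\delta_0,\qquad |\mathcal L\zeta|\leq\delta\min_{\supp\chi}|F| .
\]
The second inequality implies $gF\geq0$, because $\chi_1=1$ on the support of $\mathcal L\zeta$. Lemma~\ref{lem:nodal} applies.
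\end{proof}

The following statement contains Theorem~\ref{thm:exact}(i). The uniformity of the duration will be used in the last step.

\begin{corollary}\label{cor:unif}
Let $\Omega$ be any cavity, let $z,z'\in\HH^\infty\setminus\{0\}$, and fix $m$ and $\eta$. There are $\tau>0$ and neighborhoods of $z$ and $z'$ in $\HH^\infty$ such that every point of the first can be steered exactly to every point of the second by a cyclic $(m,\eta)$-small motion of duration $\tau$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:nonres} and Remark~\ref{rem:transfer}, we may assume that $\Omega$ is non-resonant and has finite contact. Every nonempty open subset of $\HH^\infty$ contains the smooth states in some $\HH^k$ ball with nonzero center. Hence Theorem~\ref{thm:sim}(i) with $q=1$ gives cyclic $(m,\eta)$-small motions with propagators $U_1,U_2$ such that $U_1z\in\mathcal V$ and $U_2Jz'\in J\mathcal V'$. The reverse of the second motion has propagator $U_3=JU_2^{-1}J$, and $z'\in U_3\mathcal V'$. The neighborhoods are $U_1^{-1}\mathcal V$ and $U_3\mathcal V'$. We concatenate the first motion, a motion from Proposition~\ref{prop:local}, and the reverse of the second.
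\end{proof}

\subsection{Step four: the control time}

\begin{proof}[Proof of Theorems~\ref{thm:exact}(ii) and~\ref{thm:sim}(ii)]
Place the origin at the center of the smallest ball containing $\Omega$, and apply Lemma~\ref{lem:shrink}. For $z\in\bigcup_NE_N$ the sequence $C_nz$ is bounded in every $\HH^k$, hence relatively compact in $\HH^\infty$. By a diagonal argument and the uniform bounds, we may assume that $C_n\to C$ strongly on every $\HH^k$. The limit $C$ is bounded below and preserves $\sigma$.

Consider a cyclic motion $\Psi$ of $\Omega$, with duration $\tau$ and propagator $V$. Its rescaling $\ell_n\Psi_{t/\ell_n}(\cdot/\ell_n)$ is a cyclic motion of $\ell_n\Omega$, with duration $\ell_n\tau$ and propagator $W_{\ell_n}^{-1}VW_{\ell_n}$. Let
\[
s_n=T-2t_n-\ell_n\tau,\qquad\text{so that}\qquad s_n\to s=T-2t_\infty>0 .
\]
For large $n$, keep the wall at rest for a time $s_n$, and then apply $\Phi^n$, the rescaled motion, and the reverse of $\Phi^n$. The result is a cyclic motion of duration $T$, with propagator $U_n=JC_n^{-1}J\,V\,C_n\e^{s_nA}$. For any $z$ and $z'$,
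\begin{equation}\label{eq:final}
U_nz-z'=JC_n^{-1}J\,(Vy_n-y_n'),\qquad y_n=C_n\e^{s_nA}z,\quad y_n'=JC_nJz' .
\end{equation}
The limits $y=C\e^{sA}z$ of $y_n$ and $y'=JCJz'$ of $y_n'$ do not depend on $\tau$.

If $z$ and $z'$ are smooth and nonzero, so are $y$ and $y'$, and the convergence holds in $\HH^\infty$. Take $\tau$ from Corollary~\ref{cor:unif} applied to $(y,y')$. For large $n$ there is a cyclic motion of duration $\tau$ with $Vy_n=y_n'$. By~\eqref{eq:final}, $U_nz=z'$. This proves Theorem~\ref{thm:exact}(ii).

In the setting of Theorem~\ref{thm:sim}, the families $(C\e^{sA}z_i)$ and $(JCJz_i')$ are linearly independent and have the same symplectic products. By Theorem~\ref{thm:sim}(i), we can fix $V$ mapping the first as close as we wish to the second in $\HH^k$. Since the $C_n^{-1}$ are uniformly bounded on $\HH^k$, formula~\eqref{eq:final} with $n$ large proves Theorem~\ref{thm:sim}(ii).
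\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}(iii)]
Choose nonzero $z,z'\in\mathrm C_c^\infty(\Omega)^2$ whose supports are at distance greater than $T$. By Proposition~\ref{prop:wp}, $U_\Phi z$ and $z'$ have disjoint supports. They are thus orthogonal in $\HH^0$.
\end{proof}

\section{Conclusions}\label{sec:concl}

In every cavity of dimension at least two, the nonzero smooth waves form a single orbit under cyclic motions of the wall. This remains true if the motions are required to be arbitrarily small, or to have a fixed duration larger than twice the circumradius. A small piece of the wall is enough to approximate, in the strong topology, every bounded linear map that preserves the symplectic form.

Three questions are not settled here. When $\diam\Omega<2R(\Omega)$, our upper and lower bounds on the minimal time do not coincide. The exact result allows the whole wall to move, and we do not determine which parts of the wall would suffice. Finally, different waves have different nodal surfaces, so Lemma~\ref{lem:nodal} does not yield an exact version of Theorem~\ref{thm:sim} for $q\geq2$.

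\end{document}
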